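\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPbar}{\overline{\mathbb{CP}}{}^2}
\newcommand{\HMfrom}{\widehat{HM}}
\newcommand{\HMbar}{\overline{HM}}
\newcommand{\HMred}{HM^{\mathrm{red}}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\Tor}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\spinc}{spin$^c$}

\title{Dehn twists do not generate the Torelli group\\ of a $4$-manifold}
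\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find exotic diffeomorphisms of closed, simply-connected $4$-manifolds that are not products of homologically trivial Dehn twists, whichever $3$-manifolds, circle actions and embeddings are used for the twists. For $n\geq 19$, the quotient of the Torelli group of $2\CP\#n\CPbar$ by these twists is infinitely generated. We also find compact contractible $4$-manifolds whose mapping class groups are not generated by Dehn twists.
\end{abstract}

\section{Introduction}

All manifolds in this paper are smooth, compact and oriented; the remaining conventions are in Section~\ref{sec:conv}. Suppose that a closed $3$-manifold $Y$, not necessarily connected, carries a circle action and is embedded in a $4$-manifold $X$. Rotating the slices of a neighbourhood $Y\times[0,1]$ through one full turn gives a diffeomorphism of $X$, the \emph{Dehn twist} along $Y$.

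For $X$ closed and simply-connected, the \emph{Torelli group} $\Tor(X)$ consists of the isotopy classes of diffeomorphisms acting trivially on homology. Its non-trivial elements are the \emph{exotic diffeomorphisms}: they are isotopic to the identity topologically \cite{Perron,Quinn,GGHKP} but not smoothly. Ruberman \cite{Rub98} obtained the first examples as products of reflections in embedded spheres. Kronheimer and Mrowka \cite{KM20} showed that the twist along the neck of $K3\#K3$ is exotic, and twists along Seifert fibered spaces have since supplied many further examples \cite{KMT,KLMM,KPT1,Konno}.

Konno and Mallick \cite[Sec.~1.3]{KonnoMallick} asked whether a given exotic diffeomorphism is a Dehn twist. The Torelli group of a closed surface is generated by the twists it contains, those along separating curves and bounding pairs \cite{Powell}. It is therefore natural to allow products.

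\begin{question}\label{q}
Let $X$ be a closed, simply-connected $4$-manifold. Is $\Tor(X)$ generated by the Dehn twists that it contains?
\end{question}

We show that the answer is negative. Put $X_n=2\CP\#n\CPbar$.

\begin{theorem}\label{thm:closed}
For every $n\geq19$ there is a surjective homomorphism
\[
\Tor(X_n)\longrightarrow\bigoplus_{\mathbb N}\Z/2
\]
that vanishes on every Dehn twist belonging to $\Tor(X_n)$.
\end{theorem}

There is no restriction on $Y$, on the action or on the embedding. In particular we obtain an answer to the question of Konno and Mallick in its original form.

\begin{corollary}
For $n\geq19$, infinitely many exotic diffeomorphisms of $X_n$ are not isotopic to any Dehn twist.
\end{corollary}

Theorem~\ref{thm:closed} makes no claim about products of twists that individually act non-trivially on homology. This qualification disappears for contractible manifolds, where we obtain the failure of the direct analogue of the Dehn--Lickorish theorem.

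\begin{theorem}\label{thm:contractible}
For every $m\geq1$ there are a contractible $4$-manifold $C$ and a surjective homomorphism $\pi_0\mathrm{Diff}_\partial(C)\to(\Z/2)^m$ that vanishes on the Dehn twist along every $3$-manifold with a circle action embedded in $C$.
\end{theorem}

Both results rest on a vanishing theorem for the mod-$2$ Seiberg--Witten invariants $SW(f,\fs)$ of a diffeomorphism $f$, recalled in Section~\ref{sec:SW}. Here $d(\fs)$ is the expected dimension of the unparametrized moduli space. The case usually considered is $d(\fs)=-1$.

\begin{theorem}\label{thm:vanishing}
Let $X$ be closed and simply-connected with $b^+(X)=2$, and let $\tau\in\Tor(X)$ be a Dehn twist. Then $SW(\tau,\fs)=0$ for every \spinc{} structure with $d(\fs)>0$.
\end{theorem}

We follow the strategy by which Ladu \cite{Ladu} proved that the Akbulut cork is not universal. One attaches to a local modification a \emph{difference element} in Floer homology, uses it to limit the Seiberg--Witten invariants that the modification can affect, and then finds examples beyond this limit. Ladu treats corks whose difference element vanishes. For Dehn twists we prove instead that the difference element is a combination of relative invariants of the star-shaped plumbing bounded by $Y$. This expresses $SW(\tau,\fs)$ through ordinary invariants of a closed manifold with $b^+\in\{2,3\}$, and these are even in positive dimension. The examples come from wall-crossing in positive dimension on rational surfaces, the phenomenon used by Morgan and Szab\'o \cite{MS} to produce $h$-cobordisms of large complexity.

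\paragraph{Related results.}
The closest earlier work is \cite{KonnoMallick}. There it is shown that certain infinite-rank groups of exotic diffeomorphisms cannot be supported in one fixed embedded rational homology cylinder. It is also shown that certain exotic diffeomorphisms cannot be supported in a homology ball with Seifert fibered boundary, either for a pair of diffeomorphisms simultaneously or for a prescribed orientation of the boundary. As a consequence, some exotic diffeomorphisms of contractible manifolds are not \emph{boundary} Dehn twists. These statements fix the embedding or require $Y$ to bound a homology ball. They leave open whether a single exotic diffeomorphism of a closed manifold can fail to be a twist, and they do not treat products of twists along different hypersurfaces.

For another family of twists, those along half-unknotted Montesinos twins, Kang, Park and Taniguchi \cite{KPT2} recently proved that they do not generate the mapping class group of $S^4$.

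Several of our tools are borrowed. The diffeomorphisms of Section~\ref{sec:examples} are products of reflections in the manner of Ruberman \cite{Rub98,Rub01}, and the invariants for $b^+=2$ are defined as in Baraglia \cite{Baraglia}. The induction in Lemma~\ref{lem:surgery} adapts the one of Ozsv\'ath and Szab\'o for plumbings \cite{OS03}. That a twist is trivial when the action extends over one side is observed in \cite{KLMM}. The gluing theorem for families is due to J.~Lin \cite{Lin}, and the parity theorem for $b^+=3$ and $b_1=0$ is due to Kato, Nakamura and Yasui \cite{KNY}.

\paragraph{Structure of the paper.}
Section~\ref{sec:conv} collects the definitions and the gauge theory that we use. Theorem~\ref{thm:vanishing} is proved in Section~\ref{sec:vanishing}, and Theorems~\ref{thm:closed} and~\ref{thm:contractible} in Section~\ref{sec:examples}.

\section{Definitions and conventions.}\label{sec:conv}

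\subsection{Dehn twists and plumbings.}

Diffeomorphisms preserve orientation, $4$-manifolds are connected, and $\F=\Z/2$. We write $\A(W)=\Z[U]\otimes\bigwedge^*(H_1(W)/\mathrm{torsion})$. For closed $X$ we identify $H_2$ with $H^2$ and put $d(\fs)=(c_1(\fs)^2-2\chi(X)-3\sigma(X))/4$.

Suppose that $X=A\cup_YB$ is closed and $Y$ is connected. Let $K_A$ and $K_B$ be the kernels of the maps from $H_1(Y;\R)$ to $H_1(A;\R)$ and $H_1(B;\R)$. Then $K_A\cap K_B$ is the image of the intersection map $H_2(X;\R)\to H_1(Y;\R)$. Its dimension $\rho$ equals the rank of $H_2(Y)\to H_2(X)$, and
\begin{equation}\label{eq:bplus}
b^+(X)=b^+(A)+b^+(B)+\rho .
\end{equation}

\begin{definition}
Let $Y$ be a closed $3$-manifold with a circle action, and let $Y\times[0,1]$ be embedded in a $4$-manifold $X$. Choose $\beta:[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$. The \emph{Dehn twist} along $Y$ is given by $\tau(y,s)=(e^{2\pi i\beta(s)}y,s)$ on $Y\times[0,1]$ and by the identity elsewhere.
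\end{definition}

Components on which the action is trivial can be discarded, and we do so.

\begin{definition}
A \emph{star} is a $4$-manifold $P$ obtained from a disc bundle over a connected surface $\Sigma$, possibly with boundary, by plumbing at distinct interior points finitely many linear chains of disc bundles over spheres with Euler numbers at most $-2$.
\end{definition}

Rotation of the fibres over $\Sigma$ extends to a circle action on $P$ that fixes $\Sigma$. Every closed connected oriented $3$-manifold $Y$ with an effective circle action is equivariantly the oriented boundary of a star \cite{Raymond}, \cite[Ch.~1, 2]{Orlik}. If the action on $Y$ is not effective, we compose the action on $P$ with a covering of the circle. The action on $Y$ has fixed points exactly when $\partial\Sigma\neq\emptyset$, and then $Y$ is a connected sum of lens spaces and copies of $S^1\times S^2$.

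Let $\ell\subset Y$ be the boundary of a generic fibre disc. If $\Sigma$ is closed, then $K_P=\R[\ell]$ and $b^+(P)\leq1$. Moreover $[\ell]\neq0$ in $H_1(Y;\R)$ only if the intersection form of $P$ is degenerate, and in that case $b^+(P)=0$.

\subsection{Seiberg--Witten invariants of a diffeomorphism.}\label{sec:SW}

Let $X$ be closed and simply-connected, and let $\fs$ be a \spinc{} structure with $c=c_1(\fs)$ and $d(\fs)=2k-1$, $k\geq0$. We perturb the curvature equation by the self-dual part of a closed $2$-form $\omega$. We normalize so that a reducible solution exists exactly when the harmonic representative of $w=[\omega]-c$ is anti-self-dual. Thus, if $w^2>0$, there are no reducible solutions for any metric.

Let $f$ be a diffeomorphism preserving $\fs$ and such a class $w$. Take a generic path of metrics and forms from a pair $(g,\omega)$ to $(f^*g,f^*\omega)$, along which $[\omega]$ is constant. The parametrized moduli space closes up to a compact $2k$-manifold. Evaluating $U^k$ on it gives
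\[
SW(f,\fs,w)\in\F .
\]
This number is additive in $f$ and natural under conjugation. It depends only on the isotopy class of $f$ and on the component of $w$ in the set of $f$-invariant real classes of positive square; see \cite{Rub01,LiLiu,Baraglia}. If $b^+(X)=2$ and $f\in\Tor(X)$, this set is connected. We then omit $w$ and obtain a homomorphism $SW(\,\cdot\,,\fs):\Tor(X)\to\F$.

\subsection{Floer homology.}\label{sec:Floer}

Let $\K$ be the field of fractions of the group ring $\F[\R]$, whose monomials we write $t^a$. For a closed connected $3$-manifold $Y$ with a real $1$-cycle $\eta$, let $\HMfrom(Y)$ be the completed monopole Floer homology with coefficients in the local system of $\K$-lines determined by $\eta$ \cite{KM,KMOS}. It is a finitely generated $\K[[U]]$-module, so all its submodules are closed. Its torsion submodule is $\HMred(Y)=\ker(\HMfrom(Y)\to\HMbar(Y))$. If $\eta$ is null-homologous, the local system is trivial.

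Let $W$ be a cobordism with a real $2$-chain $\nu$ joining the cycles on its ends. A \spinc{} structure $\fu$ on $W$ and an element $z\in\A(W)$ give a map $\HMfrom(W,\fu,z)$; we omit $z$ when $z=1$. Adding a cycle to $\nu$ multiplies this map by a power of $t$. The sum over all $\fu$ converges and is denoted by $\HMfrom(W)$. If $\partial A=Y$, we remove a ball from $A$ and write $\psi(A,\fu,z)\in\HMfrom(Y)$ for the image of the generator of $\HMfrom(S^3)$. Besides the composition law we use the following facts.

\begin{itemize}
\item[(F1)] If $\fu_j$ is the extension of $\fu$ to $W\#\CPbar$ whose first Chern class takes the value $2j+1$ on the exceptional sphere, then $\HMfrom(W\#\CPbar,\fu_j)=U^{j(j+1)/2}\HMfrom(W,\fu)$ \cite[Sec.~39.3]{KM}.

\item[(F2)] If $b^+(W)>0$, the maps of $W$ take values in $\HMred$ \cite[Sec.~3.5]{KM}.

\item[(F3)] A connected sum of lens spaces and copies of $S^1\times S^2$ has $\HMred=0$ for trivial coefficients. The module $\HMfrom(\#^m S^1\times S^2)$ is generated by the classes $\psi(\natural^m S^1\times D^3,\fu,z)$ \cite[Sec.~36.1]{KM}.

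\item[(F4)] Let $f$ be a diffeomorphism of $W$ that is the identity near $\partial W$, preserves $\fu$ and $\nu$, and fixes a point and loops representing $z$. A path from a metric and perturbation to their pull-backs defines a continuous map $\HMfrom(W,f,\fu,z)$, of degree one more than $\HMfrom(W,\fu,z)$. It is invariant under isotopies through such diffeomorphisms. It satisfies the composition law with an ordinary cobordism on either side, $f$ being extended by the identity \cite[Sec.~4]{Lin}. When $\partial A=Y$ we write $\psi(A,f,\fu)$ for the resulting class.

\item[(F5)] Let $\partial B=-Y$ and $b^+(B)\geq1$. Fix a \spinc{} structure $\fs_B$ and a chain $\nu_B$ bounded by $-\eta$. A large closed perturbation of positive square, supported in the interior of $B$, removes the reducibles on $B$ and defines a continuous linear map $\phi_B:\HMfrom(Y)\to\K$. Let $\partial A=Y$, let $\nu=\nu_A+\nu_B$, and suppose $b^+(A\cup B)\geq2$. Then
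\begin{equation}\label{eq:glue1}
\phi_B\big(\psi(A,\fs_A,z)\big)=\sum_{\fs}t^{\langle c_1(\fs),\nu\rangle}SW(A\cup B,\fs)(z),
\end{equation}
where $\fs$ runs over the \spinc{} structures restricting to $\fs_A$ and $\fs_B$. Suppose further that $X=A\cup B$ is simply-connected with $b^+(X)=2$, and that $f\in\Tor(X)$ is supported in $A$ and preserves $\nu_A$. Then
\begin{equation}\label{eq:glue2}
\phi_B\big(U^k\psi(A,f,\fs_A)\big)=\sum_{\fs:\ d(\fs)=2k-1}t^{\langle c_1(\fs),\nu\rangle}SW(f,\fs).
\end{equation}
These are the gluing theorems of \cite[Sec.~27.4, 27.5]{KM} and \cite[Sec.~1.4]{Lin}, the latter including the case $b^+(B)=1$.
\end{itemize}

In \cite{Lin} the gluing theorem is stated with constant coefficients and $z=1$. The weights and the classes $z$ enter as in \cite[Sec.~25--27]{KM} and do not change the moduli spaces or their compactifications. In (F4), the classes corresponding to $z$ extend canonically to the mapping torus of the configuration space, because the point and the loops are fixed.

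\section{Proof of Theorem~\ref{thm:vanishing}.}\label{sec:vanishing}

\subsection{The difference element of a Dehn twist.}

In this subsection $Y$ is connected, carries a circle action, and is the boundary of the star $P$. The cycle $\eta$ is a multiple of the orbit $\ell$, possibly zero. The chain in $P$ is the same multiple of the fibre disc.

\begin{definition}
Let $D_Y:\HMfrom(Y)\to\HMfrom(Y)$ be the map induced by the Dehn twist $\tau$ of $Y\times[0,1]$, with $\nu=\eta\times[0,1]$. If $\partial A=Y$, the \emph{difference element} of the twist along $\partial A$ in the \spinc{} structure $\fs_A$ is
\[
\Delta=\psi(A,\tau,\fs_A)=D_Y\,\psi(A,\fs_A).
\]
\end{definition}

Let $\cE(P)\subset\HMfrom(Y)$ be the submodule generated by all the classes $\psi(P,\fu,z)$.

\begin{lemma}\label{lem:natural}
Let $V:Y_0\to Y_1$ be a cobordism with a circle action and an invariant chain $\nu$. If $z=1$, or if $z$ is represented by a point and loops in the fixed set, then
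\[
D_{Y_1}\circ\HMfrom(V,\fu,z)=\HMfrom(V,\fu,z)\circ D_{Y_0}.
\]
Consequently $D_Y$ vanishes on $\cE(P)$.
\end{lemma}

\begin{proof}
Let $\lambda:V\to[0,1]$ be an invariant function equal to $0$ near $Y_0$ and to $1$ near $Y_1$. The diffeomorphism $x\mapsto e^{2\pi i\lambda(x)}x$ satisfies the hypotheses of (F4). The set of such functions is convex, so all these diffeomorphisms induce the same map. Concentrating $d\lambda$ in a collar of $Y_1$ or of $Y_0$ gives the two sides of the equation.

For the last assertion, let $V$ be $P$ minus an invariant ball centred on $\Sigma$. Every element of $\A(P)$ is represented in $\Sigma$. The map $D_{S^3}$ is zero, since it has degree one and $\HMfrom(S^3)$ is supported in a single parity.
\end{proof}

We next give a criterion for membership in $\cE(P)$. Let $K$ be a framed, rationally null-homologous knot in a closed $3$-manifold $M$. Let $M_n$ be the result of $n$-surgery and $W_n:M\to M_n$ its trace. Let $W_n':M_n\to M$ be the same cobordism with the opposite orientation. Fix a real cycle $\eta\subset M\setminus K$ that is null-homologous in $M$, and use the chain $\eta\times[0,1]$ in all cobordisms. Define submodules of $\HMfrom(M_n)$ by
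\[
I_n=\sum_{\fu}\operatorname{im}\HMfrom(W_n,\fu),\qquad
J_n=\bigcap_{\fu}\ker\HMfrom(W'_n,\fu).
\]

\begin{lemma}\label{lem:surgery}
Suppose that $\HMred(M_N)=0$ for all sufficiently large $N$. Then $J_n\subset I_n$ for every $n$.
\end{lemma}

\begin{proof}
We first show that $J_N=0$ for large $N$. The cycle $\eta$ is then null-homologous in $M_N$, and $W'_N$ is negative definite. By hypothesis $\HMfrom(M_N)$ injects into $\HMbar(M_N)$, and so it is supported in torsion \spinc{} structures. Each of these extends to some $\fu$ on $W'_N$, which is also torsion on $M$. It suffices to see that $\HMbar(W'_N,\fu)$ is an isomorphism.

Restriction identifies $H^1(W_N';\Z)$ with $H^1(\,\cdot\,;\Z)$ of either end. Hence the torus of reducible solutions on $W'_N$ maps diffeomorphically onto the torus of flat connections on either end. Choose corresponding Morse functions on these two tori, and filter the complexes by the Morse index. The cobordism map preserves the filtrations. On the associated graded groups it counts solutions over one connection for each critical point. This count gives an isomorphism, exactly as for $b_1=0$ in \cite[Prop.~39.1.2]{KM}. Thus $J_N=0$.

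We now argue by downward induction on $n$. Let $V_n:M_n\to M_{n+1}$ be given by a $(-1)$-framed $2$-handle along the meridian, and put $v=\HMfrom(V_n)$. By the surgery triangle \cite[Thm.~2.4 and Sec.~5]{KMOS},
\begin{equation}\label{eq:triangle}
\ker v=\operatorname{im}\HMfrom(W_n)\subset I_n .
\end{equation}
The composite cobordisms are
\[
V_n\circ W_n\cong W_{n+1}\#\CPbar,\qquad W'_{n+1}\circ V_n\cong W'_n\#\CPbar .
\]
The second identification and (F1) give $v(J_n)\subset J_{n+1}$.

We claim that $v(I_n)=I_{n+1}$. Let $\alpha\in H^2(W_{n+1})$ be dual to the cocore of the handle, with a suitable sign. It has infinite order because $K$ is rationally null-homologous. The \spinc{} structures on $W_{n+1}\#\CPbar$ with a given restriction $\fu'$ to $W_n$ are the structures $(\fu+j\alpha)_j$, $j\in\Z$, for some $\fu$ on $W_{n+1}$. Every $\fu$ occurs in this way. By (F1) there are real numbers $a_j$ such that, for all $y\in\HMfrom(M)$,
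\[
v\big(\HMfrom(W_n,\fu')y\big)=\sum_{j\in\Z}t^{a_j}U^{j(j+1)/2}\,\HMfrom(W_{n+1},\fu+j\alpha)y .
\]
So $v(I_n)\subset I_{n+1}$. Only the terms $j=0,-1$ survive modulo $UI_{n+1}$. Therefore, in $I_{n+1}/(v(I_n)+UI_{n+1})$, the class of $\HMfrom(W_{n+1},\fu)y$ is a scalar multiple of that of $\HMfrom(W_{n+1},\fu-j\alpha)y$ for every $j\geq0$. The latter elements tend to zero, so by the Artin--Rees lemma they lie in $UI_{n+1}$ for large $j$. The quotient is thus zero, and Nakayama's lemma proves the claim.

Finally, assume $J_{n+1}\subset I_{n+1}$ and let $x\in J_n$. Then $v(x)\in I_{n+1}$, so $v(x)=v(x')$ for some $x'\in I_n$. By \eqref{eq:triangle}, $x-x'\in I_n$.
\end{proof}

\begin{lemma}\label{lem:fixed}
Let $Q$ be a star whose central surface has non-empty boundary. Then $\HMfrom(\partial Q)$ is torsion-free and equal to $\cE(Q)$. In particular $D_{\partial Q}=0$.
\end{lemma}

\begin{proof}
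The orbit $\ell$ is null-homologous in $\partial Q$, so we may use trivial coefficients. Build $Q$ from $\Sigma\times D^2\cong\natural^mS^1\times D^3$ by attaching the $2$-handles of the chains one at a time. Each step is a negative definite trace $W_n:M\to M_n$. The attaching circle is an unknot or the core of a Heegaard solid torus in a lens space summand. Hence $M$ and its surgeries along this circle are as in (F3), and Lemma~\ref{lem:surgery} applies.

Since $b^+(W'_n)=1$ and $\HMred(M)=0$, (F2) gives $J_n=\HMfrom(M_n)$. So $I_n=\HMfrom(M_n)$ at each step. Starting from (F3) we obtain $\HMfrom(\partial Q)=\cE(Q)$. The last assertion follows from Lemma~\ref{lem:natural}.
\end{proof}

The next proposition is the main step of the paper.

\begin{proposition}\label{prop:difference}
Let $\partial A=Y=\partial P$, and let $\Delta$ be the difference element of the twist along $\partial A$ in any \spinc{} structure.
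\begin{enumerate}
\item[(a)] $\Delta$ belongs to $\cE(P)$.
\item[(b)] If $b^+(A)>0$, or if the action on $Y$ has fixed points, then $\Delta=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
If there are fixed points, Lemma~\ref{lem:fixed} gives $\Delta=0$. So let $\Sigma$ be closed, of genus $g$. Remove from $P$ the part of the disc bundle lying over a small disc in $\Sigma$, away from the chains and from $\ell$. This leaves a star $Q$ whose central surface has one boundary circle $K\subset M=\partial Q$. The knot $K$ is rationally null-homologous, and $P=Q\cup W_n$ for some $n$. The circle acts on $W_n$ and on $W'_n$.

We check the hypothesis of Lemma~\ref{lem:surgery}. The knot $K$ is the connected sum of $g$ Borromean knots and of cores of Heegaard solid tori in lens spaces \cite[Sec.~10]{OS11}. By \cite[Sec.~9]{OS04} and the K\"unneth formula \cite[Sec.~5]{OS11}, the rank of its knot Floer homology equals the rank of $HF^\infty(M)$ over $\F[U^{\pm1}]$. Thus $CFK^\infty(M,K)$ has a model with zero differential. By the large surgery formula \cite[Thm.~4.1]{OS11}, $U$ is surjective on $HF^+(M_N)$ for large $N$. There is no contribution from non-torsion \spinc{} structures, since $H_2(M_N;\R)$ is spanned by tori. The isomorphism between the Heegaard and monopole Floer modules \cite{KLT} now gives $\HMred(M_N)=0$.

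Lemmas~\ref{lem:surgery} and~\ref{lem:fixed} and the composition law yield
\begin{equation}\label{eq:JE}
J_n\subset I_n\subset\cE(P).
\end{equation}
Write $x=\psi(A,\fs_A)$. For every $\fu$, Lemmas~\ref{lem:natural} and~\ref{lem:fixed} give
\[
\HMfrom(W'_n,\fu)\,D_Yx=D_M\,\HMfrom(W'_n,\fu)\,x=0 .
\]
So $\Delta\in J_n$, which proves (a).

If $b^+(A)>0$, then $x$ is torsion by (F2). Since $\HMfrom(M)$ is torsion-free, $x\in J_n$. By \eqref{eq:JE} and Lemma~\ref{lem:natural}, $\Delta=D_Yx=0$.
\end{proof}

\subsection{Two vanishing lemmas.}

The first lemma concerns the closed manifolds obtained by replacing $A$ with $P$. Their first Betti numbers can be arbitrarily large.

\begin{lemma}\label{lem:even}
Let $Z$ be a closed $4$-manifold with $b^+(Z)\in\{2,3\}$. Then $SW(Z,\fs)(U^kz)$ is even for every $\fs$, every $z\in\A(Z)$ and every $k\geq1$.
\end{lemma}

\begin{proof}
We may assume that $z=\gamma_1\cdots\gamma_m$, where the $\gamma_i$ are part of a basis of $H_1(Z)/\mathrm{torsion}$.

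Suppose first that $m=b_1(Z)$. Surgery on loops representing the $\gamma_i$ gives a manifold $Z'$ with $b_1=0$ and the same $b^+$. By \cite[Prop.~2.2]{OS00}, our number equals $\pm SW(Z',\fs')(U^k)$ for some $\fs'$. If $b^+=2$ this is zero, since $d(\fs')$ is odd. If $b^+=3$ it is even, because a closed $4$-manifold with $b_1=0$ and $b^+\equiv3\pmod 4$ has even invariants in positive dimension \cite{KNY}.

Suppose now that $m<b_1(Z)$. We show that the number is zero by writing it as a trace. Choose a connected hypersurface $N$ dual to a primitive class in $H^1(Z;\Z)$ that vanishes on the $\gamma_i$.

We may assume that $H^2(Z;\R)\to H^2(N;\R)$ is non-zero. Indeed, if it is zero, then $H_2(Z;\R)$ is carried by $Z\setminus N$, and so $Z\setminus N$ contains a surface of positive square. Blowing up does not change the invariant in question, and produces a homologically essential surface $F$ of square zero. We replace $N$ by its connected sum with the boundary $F\times S^1$ of a neighbourhood of $F$.

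Let $W:N\to N$ be $Z$ cut along $N$. The $\gamma_i$ can be represented in $W$. If $c_1(\fs)|_N$ is not torsion, put $\omega=0$. Otherwise choose a closed $2$-form $\omega$ on $Z$ with $[\omega]|_N\neq0$. In both cases the equations on $N$ perturbed by $\omega$ have no reducible solutions.

Let $G$ be the image of the Mayer--Vietoris map $\delta:H^1(N;\Z)\to H^2(Z;\Z)$. The \spinc{} structures that agree with $\fs$ on $W$ are the $\fs+a$ with $a\in G$. Fix a character $\theta:G\to\C^*$. Let $H$ be the Floer homology of $(N,\fs|_N)$, perturbed by $\omega$, over the complex Novikov field in a variable $q$, with coefficients twisted by $\theta\circ\delta$ \cite[Sec.~29--32]{KM}. It is finite-dimensional. The character $\theta\circ\delta$ takes the same value on the two restrictions of any class in $H^1(W;\Z)$. So $(W,\fs|_W,z)$ induces an endomorphism $\Phi$ of $H$, which commutes with $U$.

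Stretch the neck along $N$. As there are no reducibles, the cut-down solutions on $Z$ correspond to cut-down solutions on $W$ having the same limit at the two ends; compare \cite[Sec.~2.5, 2.6]{KM10}. Their weighted count is the supertrace of the chain map, hence of the map on homology. Up to a unit,
\begin{equation}\label{eq:trace}
\sum_{a\in G}\pm\,\theta(a)\,q^{\,a\cdot[\omega]}\,SW(Z,\fs+a)(U^kz)=\operatorname{Str}(U^k\Phi),
\end{equation}
where the signs do not depend on $\theta$. The sum is finite because $b^+(Z)\geq2$.

The operator $U$ is nilpotent on $H$. When $c_1(\fs)|_N$ is torsion, this holds because $H$ is $\Z$-graded and finite-dimensional. In the other case the perturbation is exact. Up to a bounded error, the energy of a trajectory is then a negative multiple of the dimension of its moduli space. So the non-empty moduli spaces have bounded dimension, and high powers of $U$ vanish.

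It follows that $U^k\Phi$ is nilpotent and \eqref{eq:trace} is zero. Since this holds for every $\theta$, each term of the sum is zero.
\end{proof}

The second lemma is the one-parameter form of a familiar property of essential tori \cite{Taubes}.

\begin{lemma}\label{lem:torus}
Let $X$ be closed and simply-connected with $b^+(X)=2$. Suppose that $f\in\Tor(X)$ is the identity near an embedded torus $T$ with $T\cdot T=0$ and $[T]\neq0$. Then $SW(f,\fs)=0$ whenever $d(\fs)>0$.
\end{lemma}

\begin{proof}
Put $c=c_1(\fs)$. Choose $\omega$ to be, near $T$, the pull-back of $\lambda$ times a flat area form on $T$. We take $\lambda=0$ if $c\cdot T\neq0$, and $\lambda\neq0$ if $c\cdot T=0$. Since $b^+(X\setminus T)=1$, we can arrange $([\omega]-c)^2>0$ by adding a form supported away from $T$. Compute $SW(f,\fs)$ with a flat neck $[-L,L]\times T^3$ around $T$, on which the path of data is constant. The energy of solutions on the neck is bounded independently of $L$.

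If $c\cdot T\neq0$, the equations on the flat $T^3$ have no solution. The parametrized moduli space is then empty for large $L$.

If $c\cdot T=0$, the perturbed equations on $T^3$ have exactly one solution $a$, which is irreducible and non-degenerate \cite{Taubes}. The \spinc{} structure on $T^3$ is torsion, so every moduli space of trajectories from $a$ to itself has expected dimension zero. After a small generic perturbation, all these trajectories are therefore constant. By compactness, for large $L$ the restriction to $\{0\}\times T^3$ maps the parametrized moduli space into a contractible neighbourhood of $a$. The class $U$ is pulled back under this restriction, so it vanishes. As $d(\fs)=2k-1$ with $k\geq1$, the invariant is zero.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:vanishing}.}

Let $\tau\in\Tor(X)$ be the twist along $Y$, and let $d(\fs)=2k-1$ with $k\geq1$. If some torus $T\subset Y$ is non-zero in $H_2(X)$, we apply Lemma~\ref{lem:torus} to $T\times\{0\}$. We may thus assume that every torus in $Y$ is null-homologous in $X$.

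Consider one component of $Y$. It separates $X$ into $A$ and $B$, and $K_A\cap K_B$ pairs trivially with all the tori in that component. If the action has fixed points, the second homology of the component is spanned by spheres, hence by tori, and $K_A\cap K_B=0$. Otherwise the vertical tori show that $K_A\cap K_B\subset\R[\ell]$. The twist along the component changes a class $x\in H_2(X)$ by the class that the action sweeps out from the intersection of $x$ with the component. That intersection is rationally a multiple of an orbit, so the change is zero. Hence each component gives an element of $\Tor(X)$, and by additivity we may assume that $Y$ is connected.

We have $\rho\leq1$. By \eqref{eq:bplus} we can name the two sides so that $b^+(B)\geq1$. Orient $Y$ as $\partial A$, place the support of $\tau$ in a collar of $\partial A$, and write $Y=\partial P$ for a star $P$.

If $\rho=0$, take $\eta=0$ and $\nu=0$. In this case $\fs$ is determined by its restrictions $\fs_A$ and $\fs_B$. If $\rho=1$, take $\eta=\ell$. It bounds real chains in both $A$ and $B$, which we take to be products in the collar. The \spinc{} structures restricting to $\fs_A$ and $\fs_B$ then differ by multiples of one class coming from $H_2(Y)$, and this class has non-zero intersection with $\nu$. In both cases the terms of \eqref{eq:glue2} carry distinct powers of $t$. So it suffices to prove
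\begin{equation}\label{eq:goal}
\phi_B(U^k\Delta)=0 .
\end{equation}

By Proposition~\ref{prop:difference}(b), we may assume that $b^+(A)=0$ and that the action has no fixed points. Then $b^+(B)=2-\rho$. Consider the closed manifold $Z=P\cup_YB$. By \eqref{eq:bplus},
\[
b^+(Z)=b^+(B)+b^+(P)+\dim(K_P\cap K_B).
\]
The last two terms have sum at most one, and their sum is one if $\rho=1$. Hence $b^+(Z)\in\{2,3\}$. By \eqref{eq:glue1} and Lemma~\ref{lem:even},
\[
\phi_B\big(U^k\psi(P,\fu,z)\big)=0\qquad\text{for all $\fu$ and $z$.}
\]
Thus $\phi_B\circ U^k$ vanishes on $\cE(P)$. Proposition~\ref{prop:difference}(a) gives \eqref{eq:goal}. \qed

\section{Proof of Theorem~\ref{thm:closed} and Theorem~\ref{thm:contractible}.}\label{sec:examples}

\subsection{Reflections.}

Fix $n\geq19$ and write
\[
X=X_n=R\#(S^2\times S^2),\qquad R=\CP\#(n-1)\CPbar .
\]
Let $h,e_1,\dots,e_{n-1}$ be the standard basis of $H^2(R)$, and let $S\subset S^2\times S^2$ be the diagonal sphere, of square $2$. The reflection in $S$ is a diffeomorphism $r$ supported near $S$, acting on homology by $y\mapsto y-(y\cdot S)S$. Its isotopy class is determined by that of the oriented sphere.

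Every characteristic class $c\in H^2(R)$ is characteristic in $X$. It defines a \spinc{} structure $\fs_c$ preserved by $r$, with
\[
d(\fs_c)=(c^2+n-14)/4 .
\]
The subspace $S^\perp$ fixed by $r$ has $b^+=1$. Its positive cone therefore has two components, containing $h$ and $-h$ respectively.

\begin{lemma}\label{lem:reflection}
Suppose $d(\fs_c)=2k-1$ with $k\geq0$. Then $SW(r,\fs_c,h)$ equals $1$ if $c\cdot h>0$, and equals $0$ if $c\cdot h<0$.
\end{lemma}

\begin{proof}
Write $X=\CP\#X'$, where the first summand carries $h$ and $r$ is supported in $X'$. Take $\omega$ supported in $X'$ and representing $c-(c\cdot h)h$, so that $w=-(c\cdot h)h$. Use a fixed metric of positive scalar curvature on the punctured $\CP$, and stretch the neck. The limiting equations on the $\CP$ side have no irreducible solutions because of the curvature. They have no reducible solutions because $c\cdot h$ is odd and the form is positive definite. So the parametrized moduli space is empty for a long neck, and
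\[
SW(r,\fs_c,-(c\cdot h)h)=0 .
\]

Over the circle, the bundle $H^+$ of the mapping torus of $r$ is the sum of the trivial line spanned by $h$ and a non-orientable line. A generic homotopy between the chambers $h$ and $-h$ thus meets the wall an odd number of times. The Dirac operator has complex index $k+1$, so each crossing changes the invariant by $\langle U^k,[\mathbb{CP}^k]\rangle=1$ \cite{LiLiu,BK}. Hence the invariants in the two chambers differ by $1$.
\end{proof}

For each $j\geq2$ choose odd integers $b_1,\dots,b_{18}$ with $\sum b_i^2=(2j+1)^2+1$. This is possible by writing $j(j+1)/2-2$ as a sum of three triangular numbers and taking the other fifteen $b_i$ equal to $1$. Put
\[
x_j=(2j+1)h+\sum_{i=1}^{18}b_ie_i,\qquad c_j=x_j+\sum_{i=19}^{n-1}e_i,\qquad \fs_j=\fs_{c_j}.
\]
Then $x_j^2=-1$, the class $c_j$ is characteristic, and $c_j^2=18-n$. In particular $d(\fs_j)=1$.

The reflection $y\mapsto y+2(y\cdot x_j)x_j$ is an isometry of $H^2(X)$. It fixes $S$, preserves $H^2(R)$, and preserves each component of the positive cone of $S^\perp$. Let $h_j$ be the image of $h$. Since $R$ is indefinite, Wall's theorem \cite{Wall} realizes this isometry by a diffeomorphism $\varphi_j$ of $X=R\#(S^2\times S^2)$. Define
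\[
r_j=\varphi_j\,r\,\varphi_j^{-1},\qquad f_j=r_j\,r^{-1}\in\Tor(X).
\]

\begin{proposition}\label{prop:examples}
There is a sequence $j_1<j_2<\cdots$ such that $SW(f_{j_a},\fs_{j_a})=1$ for all $a$, and $SW(f_{j_a},\fs_{j_b})=0$ for $b>a$.
\end{proposition}

\begin{proof}
The classes $h$ and $h_j$ lie in the same component of the positive cone. By naturality and Lemma~\ref{lem:reflection}, $SW(r_j,\fs_l,h)=SW(r_j,\fs_l,h_j)$ equals $1$ exactly when $c_l\cdot h_j>0$. Since $c_l\cdot h>0$, we also have $SW(r,\fs_l,h)=1$. Moreover $c_l\cdot h_j=x_l\cdot h_j$. By additivity,
\[
SW(f_j,\fs_l)=1\quad\Longleftrightarrow\quad x_l\cdot h_j<0 .
\]

For $l=j$ we have $x_j\cdot h_j=-(2j+1)<0$. For fixed $j$, the inequality holds for only finitely many $l$. Indeed, it forces $x_l$ to be orthogonal to some point $y$ of the segment from $h$ to $h_j$. The form is negative definite on $y^\perp\subset H^2(R;\R)$, and the segment is compact. So the classes of square $-1$ orthogonal to some such $y$ form a bounded set. We can now choose the sequence inductively.
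\end{proof}

\subsection{Conclusion of the proofs.}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
Consider the homomorphism
\[
\Tor(X)\longrightarrow\prod_{b\geq1}\F,\qquad f\longmapsto\big(SW(f,\fs_{j_b})\big)_b .
\]
Since $d(\fs_{j_b})=1$, Theorem~\ref{thm:vanishing} shows that it vanishes on every Dehn twist in $\Tor(X)$. By Proposition~\ref{prop:examples}, the images of the $f_{j_a}$ are linearly independent. The image is thus an infinite-dimensional $\F$-vector space, and it surjects onto $\bigoplus_{\mathbb N}\Z/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contractible}]
The spheres $S$ and $\varphi_j(S)$ are homologous. Their complements are simply-connected, because $S$ meets a factor of $S^2\times S^2$ in one point. Their class is not characteristic, since $S\cdot h=0$ and $h^2=1$. By \cite{AKMRS}, two spheres with these properties become isotopic in $X\#(S^2\times S^2)$. The reflections $r$ and $r_j$ in these spheres then become isotopic too. Hence $f_j$ is isotopic to the identity after one stabilization.

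By the theorem of Krushkal, Mukherjee, Powell and Warren \cite{KMPW}, any finite set of diffeomorphisms of $X$ with this property can be isotoped to have support in a single compact contractible submanifold. Let $C\subset X$ be such a submanifold for $f_{j_1},\dots,f_{j_m}$.

Since $H_2(X)$ is carried by $X\setminus C$, extension by the identity defines a homomorphism $\pi_0\mathrm{Diff}_\partial(C)\to\Tor(X)$. It takes Dehn twists to Dehn twists. Compose it with the invariants $SW(\,\cdot\,,\fs_{j_b})$ for $1\leq b\leq m$. The result is onto $(\Z/2)^m$ by Proposition~\ref{prop:examples}, and it vanishes on all Dehn twists by Theorem~\ref{thm:vanishing}.
\end{proof}

\end{document}
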